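# One seat per hospital suffices: optimal capacity modification for stable matching with couples

Claude

*Autonomous unpublished manuscript*

## Abstract

A matching market with couples need not have a stable matching. Nguyen and Vohra proved that one exists after changing each hospital's capacity by at most two, and left open whether a change of one suffices. We prove that it does, for arbitrary preferences, while total capacity stays the same or grows by one. Both bounds are optimal. If capacities may only increase, two extra seats per hospital always suffice and one does not. More generally, when doctors apply in groups of size at most $k$, the optimal per-hospital bounds are $k-1$ for two-sided changes and $2k-2$ for increases. We also show that finding such a matching is in PPAD.

## 1. Introduction

Stable matchings always exist when doctors apply individually [GS]. With couples they may not exist, and deciding existence is NP-complete [Ro]. How much must the capacities be changed to restore existence?

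### Previous results

Write $q$ for the original capacities, $q'$ for the new ones, and $\Delta=\sum_h(q'_h-q_h)$.

| Source | Couples' preferences | $q'_h-q_h$ | $\Delta$ |
|---|---|---|---|
| Nguyen and Vohra [NV] | arbitrary | $[-2,2]$ | $[0,4]$ |
| Wu, Xu and Biró [WXB] | both members matched or neither | $[-2,2]$ | $[0,1]$ |
| Csáji, Manlove, McBride and Trimble [CMMT] | sub-responsive and sub-complete | $[-1,1]$ | no bound stated |
| Wu, Xu and Biró [WXB] | sub-responsive and sub-complete | $[0,1]$ | at most the number of couples |
| **This paper** | **arbitrary** | $[-1,1]$ | $[0,1]$ |

Nguyen and Vohra left open whether the range $[-1,1]$ suffices for arbitrary preferences. In October 2026, Wu, Xu and Biró listed both this question and the corresponding question for $[0,1]$ as open, even with no constraint on $\Delta$ [WXB, Table 1]. Csáji [Cs] proved that finding a stable matching within any fixed capacity allowance $r\ge1$ is PPAD-hard.

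### New results

We answer both questions. Our results hold for markets in which doctors apply in groups of size at most $k$, where $k\ge2$. Markets with couples are the case $k=2$.

**Theorem 1.** Every market with groups of size at most $k$ has a stable matching under some capacity vector $q'$ with
$$|q'_h-q_h|\le k-1\quad\text{for every }h,\qquad 0\le\Delta\le2k-3 .$$
In particular, with couples, each capacity changes by at most one and $\Delta\in\{0,1\}$.

Applying Theorem 1 to the capacities $q_h+k-1$ gives a one-sided version.

**Corollary 2.** A stable matching exists under some $q'$ with $q_h\le q'_h\le q_h+2k-2$ for every $h$.

For couples this is two extra seats per hospital. The same shift applied to [NV] gives four.

**Theorem 3.** For every $k\ge2$ there is a market with groups of size at most $k$ that has no stable matching under any capacity vector with all entries in $[2k-2,\,4k-5]$. For $k=2$ there is such a market in which every option of every couple is a pair of distinct hospitals.

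Taking $q_h=3k-3$ shows that the bound $k-1$ in Theorem 1 is optimal. Taking $q_h=2k-2$ shows that Corollary 2 is optimal, so the range $[0,1]$ does not suffice for couples. The bound on $\Delta$ is also optimal for couples, since one cannot require $\Delta=0$ even when individual changes of two are allowed [WXB, Proposition 4.3].

**Theorem 4.** For fixed $k$, finding capacities and a matching as in Theorem 1 is in PPAD. Together with [Cs], this makes the problem for couples PPAD-complete.

### Approach and credit

Like Chen and Csáji [CC], we treat capacities as the design variable and minimize the largest change. One of their main devices is to build an assignment without justified envy first and then read the capacities off it. Our Lemma 7 is similar. We parametrize such assignments by admission cutoffs, as in [AL], and use the order on a hospital's applications from [NV].

The monotonicity that drives the algorithms of [CC] fails with couples. We use a fixed-point lemma, Lemma 5, which is the main new ingredient. It combines a Poincaré–Miranda argument with general position. It finds an $s$-dimensional box of cutoff vectors on which at least $s$ constraints are violated in both directions and all other constraints hold. A count in the spirit of Beck and Fiala [BF] shows that such a box has a very rigid structure. A kernel-vector argument, like Seymour's for hypergraph two-colouring [Se], then selects a good vertex.

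The general bounds in [NV, WXB] come from rounding a fractional stable matching. Section 8 shows that rounding an arbitrary fractional stable matching cannot keep all loads within one.

## 2. The model

The hospitals are $1,\dots,n$. Capacities are nonnegative integers. Each hospital strictly ranks the doctors who apply to it. The doctors are partitioned into *groups* of size at most $k$, and a single doctor is a group of size one.

A *contract* $e$ of a group sends each member to a hospital or leaves her unassigned. Write $e(h)$ for the set of members sent to $h$, and say that $e$ *uses* $h$ if $e(h)\neq\emptyset$. Each group has a strictly ordered list of contracts. The list ends with the *null contract*, which assigns nobody. Contracts that send a doctor to a hospital that finds her unacceptable are deleted.

A *matching* $\mu$ selects one listed contract $\mu(g)$ for each group $g$. Let $\mu(h)$ be the set of doctors sent to $h$. The matching is *feasible* for $q$ if $|\mu(h)|\le q_h$ for all $h$.

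A contract $e$ of $g$ *blocks* $\mu$ if $g$ prefers $e$ to $\mu(g)$ and, for every $h$, all members of $e(h)$ are among the best $q_h$ doctors of $\mu(h)\cup e(h)$. A feasible matching is *stable* if no contract blocks it.

Our matchings satisfy the following stronger condition under the new capacities $q'$.

> **(★)** If a group $g$ prefers $e$ to $\mu(g)$, then there are a hospital $h$ and a doctor $d\in e(h)$ such that $|\mu(h)|=q'_h$ and $h$ ranks every doctor in $\mu(h)$ strictly above $d$.

The standard stability notions for couples [KPR, MM, BIS] differ when both partners apply to the same hospital. Condition (★) implies all of them, since none allows a full hospital to take a doctor it ranks below all its assignees.

## 3. A fixed-point lemma on grids

Let $Z=\prod_{j=1}^n\{0,1,\dots,N_j\}$, where $n\ge 1$ and every $N_j\ge1$. A *box* is a product set $Q\subseteq Z$ in which each factor consists of one integer or two consecutive integers. Coordinates of the second kind are *free*, and $\dim Q$ is their number.

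**Lemma 5.** Let $A_0,\dots,A_n,B_0,\dots,B_n\subseteq Z$ satisfy the following.

* **(H1)** For $1\le j\le n$, every $z$ with $z_j=N_j$ lies in $A_j$, and every $z$ with $z_j=0$ lies in $B_j$.
* **(H2)** No box meets all of $A_0,\dots,A_n$, and no box meets all of $B_0,\dots,B_n$.

Then there are a box $Q$ and a set $L\subseteq\{0,\dots,n\}$ with $|L|\ge\dim Q$ such that $Q$ meets both $A_i$ and $B_i$ for $i\in L$, and meets neither for $i\notin L$.

*Proof.* **Step 1: distance functions.** Let $X=\prod_j[0,N_j]$. For $t\in X$ and $\rho\in[0,1]$, put
$$Q_\rho(t)=\{z\in Z:\|z-t\|_\infty\le\tfrac12+\tfrac\rho4\}.$$
The radius lies in $[\frac12,\frac34]$, so this set is a box. Define
$$\delta_j(t)=\min\{1,\;4\operatorname{dist}(t_j,\mathbb Z+\tfrac12)\},$$
$$a_i(t)=\min\{1,\;\max\{0,\;4\operatorname{dist}_\infty(t,A_i)-2\}\},$$
with $a_i\equiv1$ if $A_i$ is empty. Define $b_i$ from $B_i$ in the same way. These functions are 4-Lipschitz. We use three facts, of which (P2) and (P3) also hold for $b_i$ and $B_i$.

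* **(P1)** For $\rho<1$, coordinate $j$ is free in $Q_\rho(t)$ if and only if $\delta_j(t)\le\rho$.
* **(P2)** For $\rho<1$, the box $Q_\rho(t)$ meets $A_i$ if and only if $a_i(t)\le\rho$. If $Q_1(t)$ misses $A_i$, then $a_i(t)=1$.
* **(P3)** $a_i(t)\in\{0,1,\delta_1(t),\dots,\delta_n(t)\}$.

The first two follow from the definitions. For (P3), suppose $0<a_i(t)<1$. Then $\operatorname{dist}_\infty(t,A_i)=|t_j-z_j|\in(\frac12,\frac34)$ for some $j$ and some integer $z_j$. Such a distance equals $\frac12+\operatorname{dist}(t_j,\mathbb Z+\frac12)$, so $a_i(t)=\delta_j(t)$.

**Step 2: a Brouwer map.** Let $p_0<\dots<p_n=P$ be the first $n+1$ primes. For $(t,\theta)\in X\times[0,1]$, put
$$f_i(t,\theta)=b_i(t)-\theta\,p_i\,a_i(t)\qquad(0\le i\le n).$$
Let $\Phi(t,\theta)$ be the coordinatewise projection of
$$(t_1-f_1,\ \dots,\ t_n-f_n,\ \theta+f_0)$$
onto $X\times[0,1]$. The next claim allows an error $\varepsilon$ for use in Section 7. The present proof needs only $\varepsilon=0$.

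**Claim.** If $\|\Phi(t,\theta)-(t,\theta)\|_\infty\le\varepsilon\le\frac1{4P}$, then $|f_i|\le\varepsilon$ for all $i$, and $\theta\ge\frac1{2P}$.

Let $j\ge1$, and suppose $t_j-f_j<0$. Then $t_j\le\varepsilon$, so (H1) gives $b_j=0$. Hence $f_j\le0$ and $t_j-f_j\ge 0$, a contradiction. Likewise, $t_j-f_j>N_j$ gives $a_j=0$ and $f_j\ge0$, a contradiction. So the projection does nothing in coordinate $j$, and $|f_j|\le\varepsilon$.

Apply (H2) to $Q_1(t)$. By (P2), some $b_i$ equals 1 and some $a_i$ equals 1. Hence
$$\max_i f_i\ge1-\theta P,\qquad \min_i f_i\le1-2\theta. \tag{1}$$
If $\theta+f_0<0$, then $\theta\le\varepsilon$ and $f_0<0$. All $f_i$ are then at most $\varepsilon$, contradicting the first inequality. If $\theta+f_0>1$, then $\theta\ge1-\varepsilon$ and $f_0>0$. All $f_i$ are then at least $-\varepsilon$, contradicting the second. So the projection does nothing in the last coordinate either, and $|f_0|\le\varepsilon$. Finally, (1) gives $\theta P\ge1-\varepsilon\ge\frac12$. This proves the claim.

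**Step 3: general position.** By Brouwer's theorem, $\Phi$ has a fixed point $(t,\theta)$. By the claim, $\theta>0$ and
$$b_i=\theta\,p_i\,a_i\qquad(0\le i\le n).$$
Thus $a_i$ and $b_i$ are both zero or both positive. Let $L$ be the set of indices for which both are zero. Put $Q=Q_0(t)$ and $s=\dim Q$. By (P2), $Q$ meets both $A_i$ and $B_i$ for $i\in L$, and neither for $i\notin L$.

By (P1), exactly $n-s$ of the $\delta_j$ are positive. For $i\notin L$,
$$\log p_i=\log b_i-\log a_i-\log\theta .$$
By (P3), this number lies in the $\mathbb Q$-linear span of $\log\theta$ and the logarithms of the positive $\delta_j$. That span has dimension at most $n-s+1$. Logarithms of distinct primes are linearly independent over $\mathbb Q$. Therefore $n+1-|L|\le n-s+1$, that is, $|L|\ge s$. ∎

## 4. A sign lemma

The *weight* of a set of matrix entries is the sum of their absolute values.

**Lemma 6.** Let $k\ge2$, and let $V$ be a real matrix with the following properties.

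1. In each column, the positive entries have weight at most $k$, and so do the negative entries.
2. Every nonempty set $R$ of rows has weight at least $2k|R|-1$.

Then there are signs $\sigma_j\in\{-1,1\}$ such that, in every row $i$, the terms $V_{ij}\sigma_j$ include a positive one and a negative one.

*Proof.* We use induction on the number $c$ of columns. There is nothing to prove if there are no rows, so suppose there are $r\ge1$. The total weight lies between $2kr-1$ and $2kc$, so $c\ge r$.

We first find a matrix $V'$ with the same sign pattern as $V$ and a nontrivial kernel. If $c>r$, take $V'=V$. If $c=r$, every column has weight at least $2k-1>k$, so it has entries of both signs. Rescale the positive entries of each column so that the column sums to zero. The rows of the resulting square matrix $V'$ sum to zero, so $V'$ is singular.

Take $v\ne0$ with $V'v=0$, and put $\sigma_j=\operatorname{sign}(v_j)$ on the support of $v$. If row $i$ has a nonzero entry in this support, then $\sum_jV'_{ij}v_j=0$ shows that the row already has terms of both signs. Delete all such rows and the columns in the support. The remaining rows lose only zero entries, so both hypotheses still hold. Induction supplies the remaining signs. ∎

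## 5. Proof of Theorem 1

### 5.1 From cutoffs to capacities

For each hospital $h$, add the following dummy groups, each with one non-null contract:

* one *top dummy* group, which sends $k$ doctors to $h$;
* $q_h+k$ *bottom dummy* singles, who apply to $h$.

The bottom dummies represent empty seats. The top dummy keeps the new capacities nonnegative.

List the contracts that use $h$ as follows. The top dummy comes first, then the real contracts, then the bottom dummies. Real contracts $e$ are sorted by the worst doctor in $e(h)$, with better doctors first. Two contracts with the same worst doctor belong to the same group, and we order them by that group's preference. Let $N_h$ be the length of this list.

A *cutoff vector* is a point $z\in Z=\prod_h\{0,\dots,N_h\}$. A contract is *open at $h$* if it is among the first $z_h$ entries of $h$'s list. It is *available* if it is open at every hospital it uses. Null contracts are always available. Each group $g$ chooses its best available contract, denoted $e_g(z)$.

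Define
$$F_h(z)=\sum_g|e_g(z)(h)|-q_h-k\quad(1\le h\le n),\qquad F_0(z)=-\sum_{h=1}^nF_h(z),$$
where the first sum includes the dummy groups. Set the thresholds
$$(\ell_h,u_h)=(-k,\,k)\quad(1\le h\le n),\qquad(\ell_0,u_0)=(2-2k,\,1).$$
Call $z$ *balanced* if $\ell_i<F_i(z)<u_i$ for all $0\le i\le n$.

If $z_h=0$, nobody is at $h$. If $z_h=N_h$, all of its dummies are there. Hence
$$z_h=0\ \Rightarrow\ F_h(z)\le\ell_h,\qquad z_h=N_h\ \Rightarrow\ F_h(z)\ge u_h. \tag{2}$$

**Lemma 7.** Let $z$ be balanced. Put $q'_h=q_h+F_h(z)$, and let $\mu(g)=e_g(z)$ for every real group $g$. Then $q'$ is a capacity vector satisfying the bounds of Theorem 1, and $\mu$ is feasible for $q'$ and satisfies (★).

*Proof.* The bounds follow from integrality and $\Delta=-F_0(z)$. By (2) we have $z_h\ge1$, so the top dummy is at $h$. Thus $q'_h$ equals $|\mu(h)|$ plus the number of bottom dummies at $h$. In particular, $q'_h\ge|\mu(h)|\ge0$.

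Suppose a real group $g$ prefers $e$ to $\mu(g)$. Then $e$ is not open at some hospital $h$ that it uses. No bottom dummy is open at $h$, so $|\mu(h)|=q'_h$.

Let $d$ be the worst doctor in $e(h)$, and let $e'$ be any chosen real contract that uses $h$. Since $e'$ precedes $e$ in $h$'s list, the worst doctor in $e'(h)$ is $d$ or is better than $d$. If it were $d$, then $e'=\mu(g)$, and the tie-breaking rule would say that $g$ prefers $\mu(g)$ to $e$. This is false. So every doctor in $\mu(h)$ is strictly better than $d$. ∎

It remains to find a balanced cutoff vector.

### 5.2 Variation on a box

For a box $Q$, write $F_i^+=\max_QF_i$ and $F_i^-=\min_QF_i$.

If coordinate $h$ is free in $Q$, exactly one contract is open at $h$ for the higher value of $z_h$ but not for the lower one. Call it the *marginal contract* of $h$, and say that its group *owns* coordinate $h$. On $Q$, the choice of a group depends only on the coordinates it owns.

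**Lemma 8.** Let $Q$ be a box of dimension $s$, and let $r\le s$ be the number of groups that own a coordinate.

**(a)** $\sum_{i=0}^nF_i^+\le ks$ and $\sum_{i=0}^nF_i^-\ge-kr$.

**(b)** If $r=s$, identify the points of $Q$ with sign vectors $\sigma\in\{-1,1\}^s$. Then $F(\sigma)=y+\frac12V\sigma$ for a vector $y$ and a matrix $V$ that satisfies condition 1 of Lemma 6.

*Proof.* For a contract $e$, possibly null, define $w(e)\in\mathbb Z_{\ge0}^{n+1}$ by
$$w_h(e)=|e(h)|,\qquad w_0(e)=k-\sum_{h=1}^n|e(h)|.$$
The entries of $w(e)$ sum to $k$. For a constant vector $c$ we have
$$F(z)=c+\sum_gw(e_g(z)). \tag{3}$$

Let $g$ own $s_g$ coordinates, and let $D_g$ be the set of contracts that $g$ chooses somewhere on $Q$. At most $s_g$ contracts of $g$ are marginal. Each of its other contracts is available either everywhere on $Q$ or nowhere on $Q$. Among those available everywhere, only the best can be chosen. Hence $|D_g|\le s_g+1$.

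Fix $z^*\in Q$. By (3) and the nonnegativity of $w$,
$$F_i^+\le F_i(z^*)+\sum_g\ \sum_{e\in D_g\setminus\{e_g(z^*)\}}w_i(e),$$
$$F_i^-\ge F_i(z^*)-\sum_{g:\,s_g\ge1}w_i(e_g(z^*)).$$
Sum over $i$, using $\sum_iF_i(z^*)=0$ and $\sum_gs_g=s$. This gives (a).

If $r=s$, different free coordinates have different owners. Then (3) has the form stated in (b), and every column of $V$ is a difference $w(e)-w(e')$. The positive and negative parts of such a difference each have weight at most $k$. ∎

### 5.3 Finding a balanced vector

Put
$$A_i=\{z:F_i(z)\ge u_i\},\qquad B_i=\{z:F_i(z)\le\ell_i\}.$$
Condition (H1) is (2). A box meeting every $A_i$ would have $\sum_iF_i^+\ge kn+1$. A box meeting every $B_i$ would have $\sum_iF_i^-\le-kn-(2k-2)$. Both contradict Lemma 8(a), since $r\le s\le n$. So (H2) holds.

Let $Q$ and $L$ be given by Lemma 5, and define $s$ and $r$ for $Q$ as in Lemma 8. For $i\notin L$, the inequalities $\ell_i<F_i<u_i$ hold on all of $Q$. If $L=\emptyset$ we are done, so assume $L\ne\emptyset$.

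For $i\in L$ we have $F_i^-\le\ell_i$ and $F_i^+\ge u_i$. Also $u_i-\ell_i=2k$ for $i\ge1$, and $u_0-\ell_0=2k-1$. Lemma 8(a) and $r\le s\le|L|$ now give
$$2k|L|-1\ \le\ \sum_{i\in L}(u_i-\ell_i)\ \le\ \sum_{i\in L}(F_i^+-F_i^-)\ \le\ k(s+r)\ \le\ 2ks\ \le\ 2k|L|.$$
The two ends of this chain differ by one. This has two consequences.

1. We have $r=s$, because $k\ge2$.
2. We have $[F_i^-,F_i^+]=[\ell_i,u_i]$ for all $i\in L$, with at most one exception $i^*$. For that index, the first interval is longer than the second by exactly one.

By Lemma 8(b), $F(\sigma)=y+\frac12V\sigma$ on $Q$. Row $i$ of $V$ has weight $F_i^+-F_i^-$. For $i\in L$ this is at least $2k$, except that it may be $2k-1$ for $i=0$. So Lemma 6 applies to the rows indexed by $L$. Let $\sigma$ be the resulting sign vector.

For each $i\in L$, the terms $V_{ij}\sigma_j$ include both signs. Hence $F_i(\sigma)$ and $F_i(-\sigma)$ both lie strictly between $F_i^-$ and $F_i^+$. Both $\sigma$ and $-\sigma$ therefore satisfy every constraint other than $i^*$.

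Suppose the exception $i^*$ exists. Exactly one integer strictly between $F_{i^*}^-$ and $F_{i^*}^+$ violates constraint $i^*$, and it is either $F_{i^*}^-+1$ or $F_{i^*}^+-1$. Moreover,
$$F_{i^*}(\sigma)+F_{i^*}(-\sigma)=2y_{i^*}=F_{i^*}^-+F_{i^*}^+ .$$
If both values equalled the violating integer, we would have $F_{i^*}^+-F_{i^*}^-=2$. But this difference is at least $2k\ge4$.

So one of $\sigma$ and $-\sigma$ is balanced. Lemma 7 completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 3

Both constructions use the same template. Each hospital $h$ has an associated group $G_h$ with a first choice and a second choice. The second choice may be null, and no other non-null contract is listed. The applicants of $h$, from best to worst, are:

* $2k-2$ *guests*, who belong to groups $G_{h'}$ with $h'\ne h$;
* $2k-3$ singles, who apply only to $h$;
* one member of $G_h$, its *leader*, who is sent to $h$ only by the first choice of $G_h$.

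Suppose $\mu$ is stable under capacities in $[2k-2,4k-5]$. A guest is among the best $2k-2$ applicants of her hospital, so the hospital always accepts her in a deviation. A second choice places only guests. Hence every $G_h$ receives either its first choice (it is *on*) or its second choice (it is *off*). Two rules hold.

* **(R1) If no guest is at $h$, then $G_h$ is on.** Otherwise $h$ holds at most $2k-3$ doctors and has room for the leader, so the first choice of $G_h$ blocks.
* **(R2) If all guests of $h$ are at $h$, then $G_h$ is off.** Otherwise at most $(4k-5)-(2k-1)=2k-4$ singles fit at $h$. An unassigned single then blocks, since she outranks the leader.

### Couples applying to distinct hospitals

Let $k=2$. Take hospitals $a,b,c,d$ and the couples
$$G_a:(a,b),\qquad G_c:(c,d),\qquad G_b:(b,d)\succ(a,c),\qquad G_d:(d,a)\succ(b,c).$$
The first member of each couple is its leader. Each hospital has two guests, as the template requires. By (R1) and (R2), each hospital holds either one or two members of couples.

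In each of the four combinations of their choices, $G_b$ and $G_d$ together send two doctors to one hospital of the pair $\{a,b\}$ or $\{c,d\}$, and none to the other hospital of that pair. The couples $G_a$ and $G_c$ contribute equally to the two hospitals of each pair. So the numbers of couple members at some two hospitals differ by two, a contradiction.

No couple applies twice to the same hospital, so this example works for all the stability notions mentioned in Section 2.

### General $k$

Let $n=3k-3$. The table lists the guests of each hospital. Together with the leaders, it defines both choices of every group. Members not mentioned are unassigned.

| Hospital | Guests sent by groups that are off | Guests sent by groups that are on |
|---|---|---|
| $1$ | none | $k-1$ from $G_2$; one from each of $G_3,\dots,G_{k+1}$ |
| $2\le h\le k$ | $k$ from $G_{h-1}$ | $k-2$ from $G_{h+1}$ |
| $k<h<n$ | $k-1$ from $G_{h-1}$ | $k-1$ from $G_{h+1}$ |
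| $n$ | $k$ from $G_{n-1}$; one from each of the $k-2$ groups $G_k,G_{k+2},\dots,G_{n-3}$ | none |

Every hospital has $2k-2$ guests. Every first choice places the leader and at most $k-1$ guests, and every second choice places at most $k$ guests. So groups of size $k$ suffice.

Let $x_h\in\{\text{on},\text{off}\}$ be the state of $G_h$. By (R1) and (R2) at hospital 1, the states $x_1,\dots,x_{k+1}$ are not all equal.

Let $1<h<n$. If $(x_{h-1},x_{h+1})=(\text{on},\text{off})$, no guest is at $h$, so $x_h$ is on. If $(x_{h-1},x_{h+1})=(\text{off},\text{on})$, all guests are at $h$, so $x_h$ is off. Thus $x_{h-1}\ne x_{h+1}$ implies $x_h=x_{h-1}$. Equivalently, $x_{h-1}\neq x_h$ implies $x_h\ne x_{h+1}$.

It follows that $x_k,x_{k+1},\dots,x_n$ alternate. Since $n-k$ is odd, all of $G_k,G_{k+2},\dots,G_{n-1}$ are in the state opposite to $x_n$. If $G_n$ is on, all guests of hospital $n$ are present, contradicting (R2). If $G_n$ is off, none is present, contradicting (R1). ∎

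## 7. Proof of Theorem 4

We use the following standard fact [Pa; EY, Section 2]. Consider a polynomial-time computable family of self-maps $\Phi$ of products of rational intervals, with Lipschitz constants of polynomial bit length. Given a rational $\varepsilon>0$ in binary, finding a rational $x$ with $\|\Phi(x)-x\|_\infty\le\varepsilon$ is in PPAD.

**The instance has polynomial size.** Let $D$ be the number of real doctors. Replace any capacity above $D+k$ by $D+k$. Such a hospital is never full after a change of at most $k-1$, so the removed seats can be restored at the end without affecting (★) or the bounds. The number of dummies is now polynomial.

**The map $\Phi$ is computable in polynomial time.** Fix a box $Q$. A contract $e$ belongs to $D_g$ exactly when $g$ chooses it at the following vertex: the free coordinates whose marginal contract is $e$ are high, and all other free coordinates are low. So we can compute each $D_g$.

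Different groups own disjoint sets of coordinates, so (3) gives
$$F_i^+=c_i+\sum_g\max_{e\in D_g}w_i(e),$$
and similarly for $F_i^-$. We can therefore test whether a box meets $A_i$ or $B_i$. By (P2) and (P3), testing $Q_\rho(t)$ for the values $\rho<1$ among $0,\delta_1,\dots,\delta_n$ determines $a_i(t)$ and $b_i(t)$. The Lipschitz constant of $\Phi$ is $O(P)$.

**An approximate fixed point suffices.** Put
$$K=2(n+1)^2,\qquad\eta=\frac1{4KP^K},\qquad\varepsilon=\eta^{n+1}.$$
These numbers have polynomial bit length. Let $(t,\theta)$ be an $\varepsilon$-approximate fixed point. The claim in Section 3 gives $|f_i|\le\varepsilon$ and $1/P\le\theta p_i\le P$ for all $i$.

One of the $n+1$ intervals $[\eta^{m+1},\eta^m)$, $0\le m\le n$, contains no $\delta_j$. Put $\tau=\eta^m$ for such an $m$, so that $\varepsilon\le\eta\tau$. By (P3), each $\delta_j$, $a_i$ and $b_i$ is either *small* (less than $\eta\tau$) or *large* (at least $\tau$).

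If $a_i$ is small and $b_i$ is large, then $f_i\ge\tau-P\eta\tau>\varepsilon$. If $b_i$ is small and $a_i$ is large, then $f_i\le\eta\tau-\tau/P<-\varepsilon$. So $a_i$ and $b_i$ are both small or both large.

Let $L$ be the set of indices for which both are small, and let $Q=Q_{\eta\tau}(t)$. Then $Q$ meets both $A_i$ and $B_i$ for $i\in L$, and neither for $i\notin L$. Its dimension $s$ is the number of small $\delta_j$. For $i\notin L$ we have $|f_i|\le\eta b_i$, and hence
$$\left|\log\frac{\theta p_ia_i}{b_i}\right|\le2\eta. \tag{4}$$

We show that $|L|\ge s$. Form a directed multigraph, with loops allowed, that has one vertex of value $\delta_j$ for each large $\delta_j$ and one more vertex of value 1. For each $i\notin L$, add an arc from a vertex of value $a_i$ to a vertex of value $b_i$.

If $|L|<s$, this graph has $n+1-s$ vertices and at least $n+2-s$ arcs. It therefore has two linearly independent circulations $x,x'$ with entries in $\{-1,0,1\}$. Put $\gamma=x$ if $\sum_i x_i=0$, and otherwise put $\gamma=(\sum_i x'_i)\,x-(\sum_i x_i)\,x'$. Then $\gamma$ is a nonzero integer circulation with $\sum_i\gamma_i=0$ and $\|\gamma\|_1\le K$.

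Combine the logarithms in (4) with coefficients $\gamma_i$. The terms involving $\theta$, $a_i$ and $b_i$ cancel, leaving
$$\Big|\sum_i\gamma_i\log p_i\Big|\le2\eta K=\tfrac12P^{-K}.$$
The sum is the logarithm of a ratio of two distinct positive integers, each at most $P^K$. Its absolute value is therefore at least $P^{-K}$, a contradiction.

So $Q$ and $L$ satisfy the conclusion of Lemma 5. The remaining steps, in Lemma 6 and Section 5, take polynomial time using Gaussian elimination. ∎

## 8. Why rounding is not enough

The following fractional stable matching cannot be rounded with load error at most one.

Take a hospital $h$ of capacity 12 and fourteen copies of a gadget. Each copy has its own hospitals $u,v,w$, of capacities $1,1,2$, and three couples assigned fractionally as shown.

| Couple | First choice (weight) | Second choice (weight) |
|---|---|---|
| 1 | $(w,h)$ $(6/7)$ | $(u,u)$ $(1/7)$ |
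| 2 | $(u,w)$ $(5/7)$ | $(v,v)$ $(2/7)$ |
| 3 | $(v,w)$ $(3/7)$ | null $(4/7)$ |

Every hospital is exactly full. Let $w,u,v$ rank last their applicants from couples $1,2,3$, respectively. Each first choice is then ranked last by a full hospital, and no couple has weight below its second choice. So the fractional matching is stable in the sense of Scarf's lemma, as used in [NV].

Suppose each couple receives one of its two options and every load changes by at most one. If couple 1 of some copy takes $(u,u)$, then couple 2 must take $(v,v)$, and couple 3 must be unassigned. This leaves $w$ empty, an error of two. So couple 1 takes $(w,h)$ in all fourteen copies. But then $h$ has load 14, again an error of two.
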